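\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[Combination of convergence groups, and flat closing]{Combination of convergence groups: a sharp criterion, and a flat that does not close}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the convergence actions of the vertex groups of a graph of groups to combine into a convergence action of its fundamental group. This gives a combination theorem for relatively hyperbolic groups, with its converse, for arbitrary relatively quasi-convex edge groups. We then show that the natural algebraic substitutes for this condition fail: there is a finite graph of finitely generated free groups whose fundamental group is not hyperbolic and contains no Baumslag--Solitar subgroup. The example is a counterexample to flat closing among compact non-positively curved square complexes.
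\end{abstract}

\maketitle

This paper has two aims. The first is to decide exactly when the boundaries of the vertex groups of a graph of groups can be glued into a boundary for its fundamental group. The second is to show that, even for graphs of free groups, hyperbolicity cannot be detected by the absence of Baumslag--Solitar subgroups.

Dahmani \cite{Dah} proved that an acylindrical finite graph of relatively hyperbolic groups, with fully quasi-convex edge groups, has a relatively hyperbolic fundamental group. He also treated certain splittings over parabolic subgroups. Bigdely and Wise \cite{BW} allowed arbitrary parabolic edge groups. Tomar \cite{T2} removed fullness under two uniform assumptions: the action on the Bass--Serre tree is relatively acylindrical, and along every long segment the limit sets of the edge groups meet in one point if the segment has infinite stabilizer, and do not meet otherwise. For general convergence groups, he asked which graphs with dynamically quasi-convex edge groups have a convergence group as fundamental group, and he treated parabolic edge groups and dynamically malnormal families \cite{T1}. The flaring theorems of Bestvina--Feighn \cite{BF} and Mj--Reeves \cite{MR} are of a different nature, since they allow the vertex groups to be distorted.

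Let $\G$ act on a tree $T$ with finite quotient. Suppose that each vertex group $\G_v$ is a convergence group on a space $M_v$, and that adjacent spaces are glued along the limit set of the edge group. A \emph{thread} is a class of points identified by these gluings. A path of $T$ \emph{carries} a thread if the thread meets $M_v$ for every vertex $v$ of the path. An \emph{extension} is a convergence action of $\G$ on a space in which the $M_v$ embed equivariantly, compatibly with the gluings, and with diameters tending to zero. Precise definitions are in Section 1.

\begin{theo}[Combination theorem]\label{A}
Let $\G$ be the fundamental group of a finite graph of convergence groups with infinite, dynamically quasi-convex edge groups.

{\rm(1)} There is an extension if and only if no ray of $T$ carries two threads.

{\rm(2)} If the vertex actions are geometrically finite, the following are equivalent:
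\begin{itemize}
\item[(a)] no bi-infinite line of $T$ carries two threads;
\item[(b)] for some $k$, no segment of length $k$ carries two threads;
\item[(c)] there is a geometrically finite extension.
\end{itemize}
In that case, there is one whose maximal parabolic subgroups are the stabilizers of the threads made of parabolic points.
\end{theo}

\begin{coro}\label{B}
Let $\G$ be the fundamental group of a finite graph of relatively hyperbolic groups. Assume that each edge group is relatively quasi-convex in both adjacent vertex groups, and inherits the same peripheral structure from both. Then $\G$ has a relatively hyperbolic structure, in which the vertex groups are relatively quasi-convex and inherit their given peripheral structures, if and only if no line of $T$ carries two threads.
\end{coro}

This contains all the cases of \cite[Theorem 0.1]{Dah}. In the first case no line carries a thread \cite[Proposition 2.2]{Dah}, and in the others no edge carries two. It also contains \cite[Theorem 1.1]{T2}, whose hypotheses imply (b), and it applies to more splittings. For instance, take the HNN extension of $\Z^2*F_2=\langle a,b\rangle*\langle c,d\rangle$, relative to $\Z^2$, given by $a\mapsto b$, $c\mapsto d$. No segment of length two carries two threads, but the axis of the stable letter carries one, although its segments of length two have trivial stabilizer.

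One would like an algebraic criterion instead. Is a finite graph of hyperbolic groups, with quasi-convex edge groups, hyperbolic as soon as it contains no Baumslag--Solitar subgroup? This is a case of a well-known question of Gromov. The answer is positive for cyclic edge groups \cite{BF}, and for mapping tori of automorphisms and of injective endomorphisms of free groups \cite{Br,Mu}. One might at least hope to replace acylindricity by the triviality of the stabilizers of rays. Both hopes fail.

\begin{theo}[A flat that does not close]\label{C}
There is a compact connected non-positively curved square complex $Y$ whose universal cover contains a flat plane, and whose fundamental group $\G$ does not contain $\Z^2$. The group $\G$ splits as a finite graph of finitely generated free groups, in such a way that no non-trivial element fixes a ray of the Bass--Serre tree. It is not hyperbolic, and it contains no Baumslag--Solitar subgroup.
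\end{theo}

Italiano, Martelli and Migliorini \cite{IMM} answered Gromov's question negatively for groups of finite type. Martelli \cite{Ma} then found a four-dimensional counterexample to the flat closing problem \cite[6.B$_3$]{Gr}, which asks whether a flat in a cocompact CAT(0) space forces a $\Z^2$ subgroup. For cube complexes, flat closing holds in the presence of a factor system, and the general case is recorded as unknown in \cite{AH}. To our knowledge, Theorem \ref{C} is the first counterexample among cube complexes, and the first in dimension two. Kari and Papasoglu \cite{KP} and Wise \cite{W} had built square complexes with flats that are not limits of periodic flats.

Theorem \ref{A} is proved in Sections 2 and 3. As in \cite{Dah}, we glue the spaces $M_v$ and add the ends of $T$. As in \cite{T1}, an end is identified with a thread that reaches it. Section 4 proves Theorem \ref{C} and is independent of the others. It uses two known ideas: tile sets that enforce a substitution \cite{Mo,DRS}, and the relation between four-way determinism and non-positive curvature \cite{KP}. An aperiodic tile set is not enough, because a flat may use tiles together with their mirror images. The new point is to control these reflections at every scale.

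\section{Graphs of convergence groups}

\subsection{Definitions}

Groups are countable, and compact spaces are metrizable and equipped with a metric. A family of subsets is \emph{null} if, for each $\epsilon>0$, only finitely many members have diameter larger than $\epsilon$.

Let $G$ act on a non-empty compact space $Z$. A sequence $(g_n)$ of distinct elements \emph{collapses from $\zeta$ to $\xi$} if $g_n\to\xi$ locally uniformly on $Z\setminus\{\zeta\}$. Then $(g_n^{-1})$ collapses from $\xi$ to $\zeta$. The action is a \emph{convergence action} if every sequence of distinct elements has a collapsing subsequence. The \emph{repelling} point $\zeta$ and the \emph{attracting} point $\xi$ are determined by the sequence unless $|Z|=2$. In that case we only allow a two-ended group acting on its ends, and we require $\xi=\lim g_n$ and $\zeta=\lim g_n^{-1}$. The \emph{limit set} of a subgroup is the set of attracting points of its sequences.

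A point $\zeta$ is \emph{conical} if some sequence collapses from $\zeta$ to a point $\xi$, while $g_n\zeta$ converges to a point other than $\xi$. An infinite subgroup is \emph{parabolic} if its limit set is one point $p$. This point is \emph{bounded parabolic} if its stabilizer acts cocompactly on $Z\setminus\{p\}$. The action is \emph{geometrically finite} if every point is conical or bounded parabolic. We use the following results.

\begin{itemize}
\item A parabolic point is not conical, and its stabilizer is parabolic. A geometrically finite action has finitely many orbits of parabolic points \cite{Tu}.
\item If the action is geometrically finite and $|Z|\geq3$, then $G$ is hyperbolic relative to its maximal parabolic subgroups, with Bowditch boundary $Z$. Thus $G$ acts properly on a proper geodesic hyperbolic space with boundary $Z$. This action is cocompact on the complement of an invariant, locally finite family of disjoint open horoballs, centered at the parabolic points \cite{Ya,Bo,Hr}. As in \cite{Hr}, parabolic subgroups need not be finitely generated.
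\end{itemize}

\begin{defi}(Graphs of convergence groups)
Let $\G$ act on a tree $T$ without inversion, with finite quotient and infinite edge stabilizers $\G_e$. A \emph{graph of convergence groups} is an equivariant family of convergence actions of the vertex stabilizers $\G_v$ on compact spaces $M_v$, with the following property. For each edge $e=vw$, the limit sets of $\G_e$ in $M_v$ and in $M_w$ are identified by a homeomorphism that matches the attracting points of sequences of $\G_e$.

We write $M_e$ for this common limit set. The edge groups are \emph{dynamically quasi-convex} if, for every $v$, the family $(M_e)_{e\ni v}$ is null in $M_v$. We assume this from now on.
\end{defi}

\begin{defi}(Threads and extensions)
A \emph{thread} $t$ is a class of the equivalence relation on $\bigsqcup_vM_v$ generated by these identifications. Its \emph{domain} is the subtree of those $v$ for which $t$ meets $M_v$. Since $T$ is a tree, $t$ meets such an $M_v$ in a single point $t(v)$. For a segment $\sigma$ starting at $v$, let $\Lambda(\sigma)\subset M_v$ be the closed set of the points $t(v)$, for the threads $t$ carried by $\sigma$.

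An \emph{extension} is a convergence action of $\G$ on a compact space $M$, with an equivariant family of embeddings $M_v\to M$ that agree on the sets $M_e$ and whose images form a null family indexed by $v$.
\end{defi}

\subsection{Uniformity}

\begin{lemma}[Separation]\label{sep}
Let $G$ act geometrically finitely on $Z$, and let $\mathcal A$ be an invariant null set of non-empty closed subsets of $Z$. There is $\epsilon>0$ such that, for all disjoint $A,B\in\mathcal A$, some $g\in G$ satisfies $\dist(gA,gB)\geq\epsilon$.
\end{lemma}

\begin{proof}
We may assume $|Z|\geq3$. In the hyperbolic space above, choose a compact set $K$ whose translates cover the closed $1$-neighborhood of the complement of the horoballs. Choose $\epsilon_0>0$ such that every geodesic line meeting $K$ has endpoints at least $3\epsilon_0$ apart.

Suppose that there are disjoint $A_n,B_n\in\mathcal A$ with $\sup_g\dist(gA_n,gB_n)\to0$. We may assume that this supremum is less than $\epsilon_0$. Let $\ell_n$ be a geodesic line from some $a_n\in A_n$ to some $b_n\in B_n$, and let $S_n=\{m\in\Z:\ell_n(m)\in GK\}$. This set is non-empty, because no horoball contains a line. For $m\in S_n$ choose $g_{n,m}$ sending $\ell_n(m)$ into $K$. Say that $m$ has type $A$ if $\diam(g_{n,m}A_n)>\epsilon_0$. Otherwise $\diam(g_{n,m}B_n)>\epsilon_0$, and we say that $m$ has type $B$.

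Since $a_n\notin B_n$, the diameter of $g_{n,m}B_n$ tends to $0$ as $m\to-\infty$ in $S_n$. So if $S_n$ is unbounded below, its very negative elements have type $A$. If it is bounded below, we adjoin $-\infty$ and give it type $A$. Symmetrically, either the very positive elements have type $B$, or we adjoin $+\infty$ with type $B$. Hence there are consecutive elements $m_n<m'_n$ of types $A$ and $B$.

If $m_n$ is finite, we may translate and extract so that $\ell_n(m_n)\in K$ and $A_n=A$ is constant. Then $B_n$ leaves every finite subset of $\mathcal A$, so $\diam B_n\to0$ and $\dist(b_n,A)\to0$. It follows that $m'_n-m_n\to\infty$, since otherwise properness would confine $B_n$ to a finite set.

In all cases, therefore, $\ell_n$ lies in a single horoball between $m_n$ and $m'_n$, for large $n$. Let $p_n$ be its center. If $m_n=-\infty$, then $p_n=a_n\in A_n$. If $m_n$ is finite, then with the normalization above the horoball meets $K$, so we may assume $p_n=p$. Then $b_n\to p$, and $p\in A$. Thus $p_n\in A_n$ along a subsequence. By symmetry, $p_n\in B_n$ along a further subsequence, which contradicts disjointness.
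\end{proof}

\begin{lemma}[From lines to segments]\label{unif}
Assume that the vertex actions are geometrically finite and that no line carries two threads. Then, for some $k$, no segment of length $k$ carries two threads. Moreover, for each $v$, the non-empty sets $\Lambda(\sigma)$, for $\sigma$ starting at $v$, form a null set.
\end{lemma}

\begin{proof}
Given $v$, $\epsilon$ and $n$, only finitely many segments $\sigma$ of length $n$ starting at $v$ have $\diam\Lambda(\sigma)\geq\epsilon$. Indeed there are finitely many choices for the first edge. The gluing along it is a homeomorphism of compact sets, so it gives a lower bound for the diameter at the next vertex, and we conclude by induction on $n$.

Suppose that segments $\sigma_n$ of length $2n$ carry two threads. After translating and extracting, they have the same midpoint $v$. By Lemma \ref{sep} applied to singletons, we may assume that their two threads are at least $\epsilon$ apart in $M_v$. After extracting again, these points converge to two distinct points, and by the first paragraph the $\sigma_n$ converge to a line. The sets $\Lambda(\sigma)$ being closed, this line carries both limit points. This contradiction gives $k$, and the last assertion then follows from the first paragraph.
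\end{proof}

\section{The boundary of a graph of convergence groups}

In Sections 2 and 3 we assume that no ray carries two threads.

\subsection{The space before gluing}

Let $N=\partial T\sqcup\bigsqcup_vM_v$, and let $\pi$ be its natural map to the set of vertices and ends of $T$. For an edge $e$ at $v$, the \emph{branch} $N_{v,e}$ is the set of points $x$ such that the geodesic $[v,\pi x]$ starts with $e$. Choose $b_e\in M_e$ for every edge $e$. Let $r_v\colon N\to M_v$ be the identity on $M_v$, and be equal to $b_e$ on $N_{v,e}$. We give $N$ the coarsest topology for which the maps $r_v$ are continuous and the branches are open and closed. These countably many maps and sets separate points, so $N$ is metrizable. The geodesic from an end to itself is understood to be empty.

\begin{lemma}[Limits in $N$]\label{lim}
Every sequence of $N$ has a subsequence $(x_n)$ of one of the following kinds, and this subsequence converges to the point $x$ indicated.
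\begin{itemize}
\item[(i)] The $x_n$ lie in one $M_v$ and converge there to $x$.
\item[(ii)] We have $x_n\in N_{v,e_n}$, with $v$ fixed and the $e_n$ distinct, and $M_{e_n}$ converges to a point $x\in M_v$.
\item[(iii)] The $\pi x_n$ converge to an end $x$.
\end{itemize}
Moreover:

$(*)$ if $x_n\to x$ and $y_n\to y$, and each vertex lies on only finitely many of the geodesics $[\pi x_n,\pi y_n]$, then $x=y$.
\end{lemma}

\begin{proof}
Start at some vertex. As long as a branch pointing away from the starting vertex contains infinitely many terms, move into it and keep only these terms. If this never stops, a diagonal subsequence is of kind (iii). If it stops at $v$, compactness of $M_v$ and nullity of $(M_e)_{e\ni v}$ give kind (i) or (ii). In each case the functions defining the topology converge to their values at $x$.

In $(*)$, for each $v$, the points $x_n$ and $y_n$ eventually lie in the same branch at $v$. So each defining function eventually takes the same value on them.
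\end{proof}

Hence $N$ is compact and each $M_v$ embeds in it. The description of limits does not involve the $b_e$, so $\G$ acts on $N$ by homeomorphisms.

\subsection{The space $M$}

The \emph{class} of a thread is the union of this thread and of the ends of its domain. By our assumption, distinct threads have disjoint classes. Each remaining end is a class by itself. We write $\sim$ for the resulting invariant equivalence relation, and $q\colon N\to M=N/{\sim}$ for the quotient map.

\begin{prop}\label{closed}
The relation $\sim$ is closed. Hence $M$ is compact and metrizable. The $M_v$ embed in $M$, where they form a null family.
\end{prop}

\begin{proof}
Suppose first that $x_n\to x$, that $s_n\to s$ in some $M_v$, and that $x_n\sim s_n$. Let $t_n$ and $t$ be the threads of $s_n$ and $s$. Each edge of $[v,\pi x]$ lies on $[v,\pi x_n]$ for large $n$, and so carries $t_n$. As the sets $M_e$ are closed, induction along $[v,\pi x]$ shows that this geodesic carries $t$, and that $t_n(u)\to t(u)$ at each of its vertices $u$. If $\pi x$ is an end, then $x\sim s$. If $\pi x=u$ is a vertex, extract a subsequence of kind (i) or (ii) at $u$. Then $t_n(u)$ is equal to $x_n$ or lies in $M_{e_n}$, so $x=t(u)\sim s$.

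Now let $x_n\sim y_n$, with $x_n\to x$ and $y_n\to y$. If $x\neq y$, then by $(*)$ some vertex $v$ lies on infinitely many of the geodesics $[\pi x_n,\pi y_n]$. The corresponding threads meet $M_v$, and the first paragraph gives $x\sim s\sim y$ for some $s\in M_v$.

The map $q$ is injective on $M_v$. If the $v_n$ are distinct and $x_n,y_n\in M_{v_n}$ converge in $N$, their limits coincide by $(*)$. This gives nullity.
\end{proof}

If all the $M_v$ are points, then $M$ is a point. If $|M|=2$, then by nullity the vertices with $|M_v|=2$ form a finite non-empty subtree, so $\G$ fixes one of them. In both cases there is nothing more to prove, and we assume $|M|\geq3$.

\section{Dynamics of $\G$ on $M$}

\subsection{The convergence property}

\begin{lemma}\label{edge}
Let $h_n\in\G_v$ collapse from $\zeta$ to $\xi$ on $M_v$, and let $e$ be an edge at $v$ such that $h_ne$ leaves every finite set. Then $h_nM_e\to\xi$.
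\end{lemma}

\begin{proof}
The diameter of $h_nM_e$ tends to $0$, which suffices unless $M_e=\{\zeta\}$. In that case $\zeta$ is parabolic, hence not conical, so $h_n\zeta\to\xi$.
\end{proof}

Let $(g_n)$ be a sequence of distinct elements of $\G$. After a diagonal extraction, for each vertex $u$, the sequence $g_nu$ is eventually constant or leaves every finite set. The vertices of the first sort form a subtree $F$, possibly empty. To show that $(g_n)$ collapses from $q(\zeta)$ to $q(\xi)$, it suffices to check the following along every subsequence:
\[
(\dagger)\qquad\text{if } x_n\to x \text{ and } g_nx_n\to y \text{ in } N, \text{ then } x\sim\zeta \text{ or } y\sim\xi .
\]

\begin{lemma}[Stationary sequences]\label{stat}
If $F\neq\emptyset$, a subsequence collapses on $M$. If the $g_n$ lie in $\G_v$ and collapse on $M_v$, its repelling and attracting points on $M$ are those on $M_v$.
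\end{lemma}

\begin{proof}
For $u\in F$ let $u'$ be the eventual value of $g_nu$. For large $n$ we can write $g_n=gh_n$ with $h_n\in\G_u$. After a diagonal extraction, each sequence of maps $g_n\colon M_u\to M_{u'}$ collapses from a point $\zeta_u$ to a point $\xi_u$. For an edge $e$ of $F$ we can take $h_n\in\G_e$, so the points attached to the two ends of $e$ are glued together. Thus all the $\zeta_u$ lie on one thread $\zeta$, and all the $\xi_u$ on one thread $\xi$. We check $(\dagger)$.

If $\pi x$ is an end of $F$, then $x\sim\zeta$. If $\pi x$ is neither a vertex nor an end of $F$, then $x\in N_{u,e}$, where $u\in F$ and $e$ leaves $F$. For large $n$ we have $g_nx_n\in N_{u',g_ne}$, and $g_nM_e\to\xi_u$ by Lemma \ref{edge}. So $y=\xi_u$.

Finally let $\pi x=u\in F$ and $x\neq\zeta_u$. If $(x_n)$ is of kind (i), then $y=\xi_u$. If it is of kind (ii), then $g_nM_{e_n}\to\xi_u$. The edges $g_ne_n$ cannot be constant along a subsequence: Lemma \ref{edge}, applied to the inverses, would give $M_{e_n}\to\zeta_u$. Hence again $y=\xi_u$.
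\end{proof}

\begin{lemma}[Escaping sequences]\label{esc}
Assume $F=\emptyset$. Let $z\in M_o$ for some vertex $o$, and extract so that $g_n^{-1}z\to\zeta$ and $g_nz\to\xi$. Then $(g_n)$ collapses on $M$ from $q(\zeta)$ to $q(\xi)$.
\end{lemma}

\begin{proof}
Suppose that $x\neq\zeta$ and $y\neq\xi$ in $(\dagger)$. By $(*)$, after extraction, a fixed vertex $u$ lies on every $[\pi x_n,g_n^{-1}o]$, and a fixed vertex $w$ lies on every $[g_n\pi x_n,g_no]$. Let $K$ be a finite subtree containing $o,u,w$. For large $n$, some edge separates $K$ from $g_n^{-1}K$. If $\pi x_n$ is on the side of $K$, then $[\pi x_n,o]$ cannot contain $g_n^{-1}w$. If it is on the other side, then $[\pi x_n,g_n^{-1}o]$ cannot contain $u$. Both cases are contradictions.
\end{proof}

So $\G$ is a convergence group on $M$, and $M$ is an extension.

\subsection{Geometric finiteness}

We now assume that the vertex actions are geometrically finite. By Lemma \ref{stat}, a conical point of $M_v$ is conical in $M$, and a parabolic point of $M_v$ is parabolic in $M$. Each thread therefore consists only of conical points, or only of bounded parabolic points.

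\begin{lemma}\label{par}
A thread $t$ of parabolic points is a bounded parabolic point of $M$.
\end{lemma}

\begin{proof}
Let $Q$ be the stabilizer of $t$, and $D$ its domain. There are finitely many $\G$-orbits of pairs $(v,p)$ with $p\in M_v$ parabolic. Hence there are finitely many $Q$-orbits of vertices in $D$. For each representative $v$, choose a compact set $K_v\subset M_v\setminus\{t(v)\}$ whose translates under $Q\cap\G_v$ cover $M_v\setminus\{t(v)\}$. Let $C_v$ be the union of $K_v$ and of the branches $N_{v,e}$ such that $e$ leaves $D$ and $M_e$ meets $K_v$. By Lemma \ref{lim}, $C_v$ is compact, and it misses the class of $t$.

A point of $N$ outside this class lies in some $M_u\setminus\{t(u)\}$ with $u\in D$, or in a branch $N_{u,e}$ with $u\in D$ and $t(u)\notin M_e$. In both cases it has a $Q$-translate in one of the $C_v$.
\end{proof}

\begin{lemma}\label{con}
An end $\eta$ that is not in the class of a thread is conical in $M$.
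\end{lemma}

\begin{proof}
Let $v_0,v_1,\dots$ be a ray to $\eta$, and let $z\in M_{v_0}$. For each $n$ there is a largest $m=m(n)>n$ such that $[v_n,v_m]$ carries a thread; otherwise compactness would give a thread carried by $[v_n,\eta)$. Put $\sigma_n=[v_m,v_n]$ and $\tau_n=[v_m,v_{m+1}]$. The sets $\Lambda(\sigma_n)$ and $\Lambda(\tau_n)$ are non-empty and disjoint in $M_{v_m}$. By Lemmas \ref{unif} and \ref{sep}, after extraction there are a vertex $o$, a number $\epsilon>0$, and elements $g_n$ such that
\[
g_nv_{m(n)}=o,\qquad \dist\big(\Lambda(g_n\sigma_n),\Lambda(g_n\tau_n)\big)\geq\epsilon .
\]
Extract so that $g_nz\to x$ and $g_n\eta\to y$. We have $g_n^{-1}z\to\eta$, so by Lemma \ref{esc} the sequence collapses from $q(\eta)$ to $q(x)$. It remains to show that $x\not\sim y$.

Suppose $x\sim y$. The points $g_nz$ and $g_n\eta$ lie in different branches at $o$, so $o\in[\pi x,\pi y]$. Hence $x\sim s\sim y$ for some $s\in M_o$. After extraction, the segments $g_n\sigma_n$ are all equal or all distinct.

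If they are all equal, this segment lies in $[o,\pi x]$, so $s\in\Lambda(g_n\sigma_n)$. If they are distinct, choose $a_n\in\Lambda(g_n\sigma_n)$, and let $x'_n\in M_{g_nv_n}$ be on the same thread. A vertex $u$ of $[g_nv_n,g_nv_0]$ satisfies $g_n\sigma_n\subset[o,u]$, and for a given $u$ this happens for finitely many $n$ only. So $x'_n\to x$ by $(*)$, and $a_n\to s$ by Proposition \ref{closed}.

In both cases $\dist(s,\Lambda(g_n\sigma_n))\to0$. The same argument, with $\eta$ in place of $z$, gives $\dist(s,\Lambda(g_n\tau_n))\to0$ along a subsequence. This contradicts the choice of $g_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In an extension, two threads carried by a ray give two distinct points that belong to infinitely many $M_v$, which contradicts nullity. The converse in (1) is Proposition \ref{closed} with Lemmas \ref{stat} and \ref{esc}. In (2), Lemma \ref{unif} gives (a)$\Rightarrow$(b). Part (1) with Lemmas \ref{par} and \ref{con} gives (b)$\Rightarrow$(c) and the parabolic subgroups. Finally (c)$\Rightarrow$(a) follows from (1).
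\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
A subgroup is relatively quasi-convex when it is geometrically finite on its limit set. This limit set is then its Bowditch boundary for the induced structure \cite{Hr}, and the subgroup is dynamically quasi-convex (\cite[Proposition 1.8]{Dah}, \cite{GP}). So a structure as in the statement gives a null family of embeddings $M_v\to\partial\G$ compatible with the gluings, and no line carries two threads.

Conversely, if the edge groups are infinite, Theorem \ref{A} applies to the Bowditch boundaries of the vertex groups, and $\G_v$ has limit set $M_v$ in $M$ by Lemma \ref{stat}. Edges with finite stabilizer carry no thread. If there are some, we remove them and apply the theorem to the components. The group $\G$ is then a graph of relatively hyperbolic groups with finite edge groups, for which the conclusion is standard (see \cite{BW}).
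\end{proof}

\section{A square complex whose flats are all aperiodic}

We first cover the plane with a hierarchy of regions, in such a way that each unit square lies in a bounded number of them. Each region stores a description of the configuration near one vertex. The squares of $Y$ are the locally consistent ways of storing such descriptions. We then show that every flat of $Y$ can be divided into $6\times6$ blocks, which form a flat of $Y$ in their turn.

\subsection{Bricks}

A \emph{cell} is a vertex, an open edge or an open face of the unit grid of $\R^2$. We write $c'\leq c$ if $c'\subset\bar c$. Each cell $x$ lies in $6c$ for a unique cell $c$, its \emph{parent}. The \emph{main lines} are the horizontal and vertical lines through $6\Z^2$. The \emph{bricks} are the translates under $6\Z^2$ of the seven closed rectangles
\[
[-2,2]^2,\quad [2,4]\times[-1,1],\quad [-1,1]\times[2,4],\quad I\times J\ \ \big(I,J\in\{[1,3],[3,5]\}\big).
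\]
We call their sides \emph{walls}. The \emph{owner} of a brick is the parent of its center. So each vertex owns one brick, each edge one, and each face four. The following facts are immediate.

\begin{itemize}
\item The bricks cover the plane, no wall lies on a main line, and each cell lies in at most four bricks.
\item A brick owned by $c$ lies in $6\operatorname{st}(c)$, where $\operatorname{st}(c)$ is the open star of $c$. Hence a brick that meets $6\bar c$ has an owner $c'\leq c$.
\item If two bricks meet, their owners are comparable for $\leq$.
\end{itemize}

A \emph{box} is a rectangle $I\times J$, with integer corners and non-empty interior, such that each side lies on a main line or in the opposite wall of a single brick. This means the left side in a right wall, the top side in a bottom wall, and so on.

\begin{lemma}[Boxes]\label{box}
All four sides of a box lie on main lines.
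\end{lemma}

\begin{proof}
We consider intervals up to translation by $6\Z$. If a vertical side is not on a main line, then $J$ lies in one of $[-2,2]$, $[2,4]$, $[1,3]$, $[3,5]$. Then some horizontal side is not on a main line, and the same holds for $I$. The case of a horizontal side is symmetric.

Let $I=[a,b]$. The left side imposes a condition on $J$, according to $a$ modulo $6$:
\[
\begin{array}{c|c|c|c|c|c}
a&0&1&2&4&3,\,5\\ \hline
J\text{ lies in}&\R&[2,4]&[-2,2]&[-1,1]&[1,3]\text{ or }[3,5]
\end{array}
\]
By symmetry, the right side imposes the condition listed under $-b$. We assign a rank to each of the fifteen possible intervals $I$, and record what these conditions imply.
\[
\begin{array}{c|l|l}
\text{rank}&I&J\\ \hline
0&[1,2],\ [-2,-1],\ [-2,1],\ [-1,2]&\text{does not exist}\\
1&[2,3],\ [3,4]&\text{is }[1,2]\text{ or }[-2,-1]\\
2&[1,3],\ [3,5]&\text{is }[2,3]\text{ or }[3,4]\\
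3&[-1,0],\ [0,1],\ [-1,1]&\text{lies in }[1,3]\text{ or }[3,5]\\
4&[-2,0],\ [0,2],\ [-2,2]&\text{lies in }[-1,1]\\
5&[2,4]&\text{lies in }[-2,2]
\end{array}
\]
In every case $J$ has smaller rank than $I$. The set of bricks is invariant under exchanging the coordinates, so $I$ also has smaller rank than $J$. This is a contradiction.
\end{proof}

\subsection{Registers}

A \emph{register} is a pair $u=(j,w)$ with $j\geq1$ and $w\in6^j\Z^2$. We call $j$ its \emph{age} and $w$ its \emph{center}. Its \emph{successor} is $u^+=(j+1,6w)$. Registers are ordered by age, and then lexicographically by center. A register is \emph{protected} at a vertex $z$ if it has age $k+2$ and $z\in6^k\Z^2\setminus6^{k+1}\Z^2$. Thus $u$ is protected at $z$ if and only if $u^+$ is protected at $6z$.

We define an open union of cells $O(u)$ for each register $u$, and we say that $u$ \emph{lives} on the cells of $O(u)$. At the same time, each brick \emph{selects} some registers. Fix a translation-invariant order on the four bricks owned by a face. The rules are as follows.

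\begin{itemize}
\item If $u=(1,w)$, then $O(u)=w+(-4,4)^2$.
\item A register is \emph{available} to a brick $R$ with owner $c$ if it lives on $c$ and none of the following holds: it has age one; $c$ is a vertex at which it is protected; it is selected by a brick with owner $c'<c$, or by an earlier brick with owner $c$. The brick $R$ selects the first four available registers, or all of them if there are fewer.
\item $O(u^+)$ is $6\,O(u)$ minus the bricks that select $u$.
\end{itemize}

Whether $u$ is selected depends only on registers of at most the same age, so this is a definition by induction on the age. The bricks that select a given $u$ are pairwise disjoint, and are contained in $6\,O(u)$.

Let $L(c)$ be the ordered set of registers living on $c$. We have $L(c')\subset L(c)$ if $c'\leq c$. Since $O(j,w)\subset w+6^{j-1}(-4,4)^2$, the set $L(c)$ contains at most four registers of each age. It contains at least one of age one. Registers of age one are never selected, so it also contains at least one of age two.

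\begin{lemma}[Bounded memory]\label{bound}
For every cell $c$, we have $|L(c)|\leq99$.
\end{lemma}

\begin{proof}
Let $L_n(c)$ be the set of registers of $L(c)$ of age at most $n$. Let $x$ be a face and $x'\leq x$, with parents $t$ and $t'$. A register of $L_{n+1}(x)\setminus L_{n+1}(x')$ has age one, or is the successor of a register selected by a brick containing $x'$, or is the successor of an element of $L_n(t)\setminus L_n(t')$. The first two sorts account for at most $4+16=20$ registers. They do not occur if $\dim x'=\dim t'$, because no wall, and no side of a square $O(1,w)$, lies on a main line. The third sort does not occur if $t'=t$. By induction, $|L_n(x)\setminus L_n(x')|$ is at most $20$ if $x'$ is an edge, and at most $40$ if it is a vertex.

Now let $R$ be a brick containing the face $x$, with owner $c\leq t$. If $R$ selects four registers of age at most $n$, then $|L_{n+1}(x)|\leq|L_n(t)|-4+4$. Otherwise $L_n(c)$ contains at most $3$ available registers, $4$ of age one, $4$ protected ones, and $44$ selected by the eleven other bricks meeting $6\bar t$. Then $|L_n(t)|\leq55+40$, so $|L_{n+1}(x)|\leq99$. The lemma follows by induction on $n$.
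\end{proof}

\begin{lemma}[Corners]\label{corner}
Let $z$ be a vertex of a face $x$. Suppose that a register of age $j$ lives on $x$, but on neither of the two edges of $x$ at $z$. Then some register of age $j+1$ lives on $z$ and is protected at $z$.
\end{lemma}

\begin{proof}
If $j=1$, then $z=w+(\pm4,\pm4)\notin6\Z^2$, and any register of age two in $L(z)$ will do.

Suppose that the register is a successor $u^+$. Assume that one of the two edges lies in a brick $R$ that selects $u$. Then $z\in R\subset6\,O(u)$, so the other edge lies in the open set $6\,O(u)$, and hence also in a brick selecting $u$. By disjointness this brick is $R$. Then $R$ contains $x$, which is absurd.

So both edges lie outside $6\,O(u)$. They are therefore on main lines, $z=6z_0$, and $u$ satisfies the hypothesis at the vertex $z_0$ of the parent of $x$. By induction, some $u'$ of age $j$ lives on $z_0$ and is protected there. The only brick containing $z$ is owned by $z_0$, and it does not select $u'$. So the successor of $u'$ lives on $z$ and is protected there.
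\end{proof}

\subsection{The complex $Y$}

If $u=(j,w)$ and $u'=(j+1,w')$ live on a common cell, their \emph{offset} is $d=6^{-j}(w-w')\in\Z^2$. It satisfies $|d|_\infty\leq4$, and it does not change when we pass to successors. The \emph{pattern} of a cell $c$ consists of:
\begin{itemize}
\item the position of $c$ modulo $6\Z^2$;
\item the ordered set $L(c)$, with its subsets $L(c')$ for $c'\leq c$;
\item its registers of age one, with the positions of their centers relative to $c$;
\item for each vertex $z\leq c$, the registers of $L(z)$ that are protected at $z$;
\item the pairs in $L(c)$ of consecutive ages, with their offsets.
\end{itemize}
Patterns are taken up to order-preserving bijections, so the ages themselves are not recorded. By Lemma \ref{bound} there are finitely many patterns. The pattern of $c$ determines that of each $c'\leq c$.

\begin{lemma}[Prediction]\label{pred}
Let $x$ be a cell in $6\bar c$. The pattern of $c$ and the position of $x$ in $6\bar c$ determine the pattern of $x$, and the partial map $u\mapsto u^+$ from $L(c)$ to $L(x)$.
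\end{lemma}

\begin{proof}
The bricks meeting $6\bar c$ have owners $c'\leq c$, so their selections can be read from the pattern of $c$. This gives the successors that live on each $x'\leq x$, with their order and their offsets. The registers of age one are determined by the position of $x$, and they come first. Those of age two are the successors of the registers of age one of $c$, whose centers are known; this gives the remaining offsets. At a vertex of $6\Z^2$ protection is inherited from $c$. At any other vertex the protected registers are those of age two.
\end{proof}

The \emph{type} of a vertex is the quadruple of the patterns of the four faces around it. Let $\Theta$ be the finite set of all types. Let $z$ be a vertex of type $\theta$. For a cell $x\subset[-6,6]^2$, let $\theta[x]$ be the pattern of $6z+x$. For $|d|_\infty\leq4$, let $\theta\cdot d$ be the type of $6z+d$. By Lemma \ref{pred}, these do not depend on the choice of $z$.

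\begin{defi}(Tiles)
A \emph{tile} is the pattern of a face $c$, together with a map $\nu\colon L(c)\to\Theta$ such that:
\begin{itemize}
\item[(T1)] if $u=(1,w)\in L(c)$, then $\nu(u)[c-w]$ is the pattern of $c$;
\item[(T2)] if $u,u'\in L(c)$ have ages $j$, $j+1$ and offset $d$, then $\nu(u)=\nu(u')\cdot d$.
\end{itemize}
We call $\nu(u)$ the \emph{value} of $u$. The edges and vertices of the tile are the pairs formed by the pattern of $c'$ and the restriction of $\nu$ to $L(c')$, for $c'<c$.
\end{defi}

Let $Y_0$ be the finite square complex with one square for each tile, in which equal edges and equal vertices are identified. Its edges are horizontal or vertical, and positions define a cellular map $Y_0\to\R^2/6\Z^2$.

\begin{lemma}[Determinism]\label{det}
Two tiles with the same vertex at a given corner have the same pattern. If they also have the same two edges at this corner, they are equal. Hence $Y_0$ is non-positively curved.
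\end{lemma}

\begin{proof}
A register of age one lives on the vertex, and by (T1) its value determines the pattern of the tile. The values of the registers living on one of the two edges agree by assumption. By Lemma \ref{corner} and (T2), every other value is determined by the value of a register living on the vertex.

The links of $Y_0$ are thus bipartite graphs without multiple edges. They have girth at least four, which is the link condition \cite[II.5]{BH}.
\end{proof}

\subsection{Flats}

Let $E$ be a plane tiled by unit squares. Consider a cellular map $f\colon E\to Y_0$ that sends faces homeomorphically to squares, and horizontal edges to horizontal edges. Its projection to $\R^2/6\Z^2$ lifts to a map $(r,s)\mapsto(\alpha(r),\beta(s))$ into $\R^2$, where $\alpha$ and $\beta$ have slope $\pm1$ on each unit interval. A \emph{fold} is a vertical line of $E$ at which $\alpha$ changes direction, or a horizontal line at which $\beta$ does. We call $f$ a \emph{flat} if two faces adjacent along a fold always carry different tiles. This is the condition for $f$ to be a local isometry.

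There is a flat without folds. Give each face of $\R^2$ its own pattern, and give the register $(j,w)$ as value the type of the vertex $6^{-j}w$. Conditions (T1) and (T2) hold by the definitions of $\theta[x]$ and $\theta\cdot d$. Let $Y$ be the component of $Y_0$ that contains this flat.

\begin{lemma}[Folds]\label{fold}
Every fold of a flat lies over a main line.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ has a local minimum of value $a\notin6\Z$. We claim that $\{a\}\times\beta(\R)$ lies in the right wall of a single brick.

Consider two tiles facing each other across the fold. They have the same left edge $e$, hence the same pattern, so their values differ at some register. Such a register does not live on $e$. It does not have age one, because a register of age two lives on $e$ and (T2) applies. Since $e$ is not on a main line, it has the same parent as the face. So the register is the successor of one selected by a brick whose right wall contains $e$. In particular each edge of $\{a\}\times\beta(\R)$ lies in a right wall, and this wall is unique.

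Two right walls on the same vertical line meet only when they belong to two bricks owned by the same face. Suppose that $\{a\}\times\beta(\R)$ passes through such a junction $z$. Take two consecutive pairs of facing tiles, one pair on each side of $z$. Between them are two horizontal edges of $Y_0$, issuing from the same vertex. These edges have the same pattern, and they are distinct by Lemma \ref{det}. So their values differ at some register $u^+$, and both pairs of tiles differ at $u^+$. By (T1), applied to a register of age one at their common vertex, the two pairs have the patterns of two adjacent faces of $\R^2$. By the previous paragraph, both bricks then select $u$. This is impossible since they meet, and the claim is proved.

The same argument applies to local maxima, and to $\beta$. Suppose now that a fold, say a vertical one, is not over a main line. Then $\beta(\R)$ is an interval of length at most four. There are folds over both of its endpoints, and one of them is not over a main line. So $\alpha(\R)$ is bounded as well, and $\alpha(\R)\times\beta(\R)$ is a box. This contradicts Lemma \ref{box}.
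\end{proof}

It follows that the preimages of the main lines cut $E$ into a grid of $6\times6$ \emph{blocks}. The map $(\alpha,\beta)$ is an isometry on each block, and we use it to orient the block and to position its cells.

\begin{prop}[Desubstitution]\label{desub}
To each block of a flat one can associate a tile, depending only on the tiles in the block, so that these tiles form a flat on the grid of blocks.
\end{prop}

\begin{proof}
\emph{The pattern.} Each corner of a block is the center of a register of age one. It lives on a connected set of cells of the block, so it has a single value there. These four registers all live on the face $x_0$ in position $(2,3)^2$, and so does some register of age two. By (T2), their values are $\theta\cdot d_1,\dots,\theta\cdot d_4$ for some $\theta\in\Theta$, where the $d_i$ are the corners of a unit square. They are therefore the types of the four corners of some face $t$ of $\R^2$. By (T1), each face of the block has the pattern of the corresponding face of $6t$. We identify the block with $6\bar t$, and its registers with the corresponding ones in $\R^2$. The pattern of $t$ is the pattern of our tile.

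\emph{The values.} Let $u\in L(t)$. Then $O(u^+)\cap6t$ is the open square $6t$ minus some pairwise disjoint bricks, each of which meets the boundary of the square in an arc or not at all. This set is non-empty and connected. So $u^+$ has a single value in the block, and we call it $\nu(u)$. By Lemma \ref{pred}, the result does not depend on the choice of $t$.

\emph{Condition} (T2). Each of the four faces around the center of the block lies in exactly one brick, and a register is selected by at most one of these four bricks. So for any $u,u'\in L(t)$, both successors live on one of these faces. Offsets are preserved by successors, so (T2) on that face gives (T2) for $\nu$.

\emph{Condition} (T1). Let $u=(1,w)\in L(t)$, and let $z$ be a corner of $t$. The registers $(1,6z)$ and $u^+$ both live on $x_0$, with offset $z-w$. By (T2), the type of $z$ is $\nu(u)\cdot(z-w)$. This type includes the pattern of $t$, which is therefore $\nu(u)[t-w]$.

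\emph{Adjacent blocks.} Consider two blocks with a common side, along a fold or not. The register of age one centered at an endpoint of this side has the same value in both blocks. Hence the corresponding edges $e$ of the two new tiles have the same pattern. Let $u\in L(e)$. It cannot be selected both by the brick owned by $e$ and by a brick owned by an endpoint of $e$. So $u^+$ lives on some edge of $6e$. By Lemma \ref{pred}, it is the same register of this edge for both blocks, so both give the same value to $u$. The two new tiles thus agree along $e$.

\emph{Folds.} The new tile determines its block. It gives all the patterns, and the values of all the registers of age at least two; the values of age one follow from (T2). Two blocks adjacent along a fold are different, since the tiles touching the fold are different. So they give different tiles.
\end{proof}

\begin{coro}\label{aper}
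No flat $f\colon E\to Y_0$ is invariant under a non-zero translation in $\Z^2$.
\end{coro}

\begin{proof}
A period $\lambda$ of $f$ preserves the grid of blocks, so $\lambda\in6\Z^2$. By Proposition \ref{desub}, $\lambda/6$ is a period of another flat. By iteration, $\lambda\in6^n\Z^2$ for all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The universal cover $\widetilde Y$ is CAT(0) by Lemma \ref{det}. The flat without folds is a local isometry, so it lifts to an isometrically embedded plane \cite[II.4.14]{BH}. Hence $\G=\pi_1Y$ is not hyperbolic.

If $\G$ contained $\Z^2$, this subgroup would act by translations on an isometrically embedded plane of $\widetilde Y$, by the flat torus theorem \cite[II.7.1]{BH}. As $\widetilde Y$ has dimension two, such a plane is a union of squares, tiled in the standard way. Its projection to $Y$ would be a flat with a period, contradicting Corollary \ref{aper}. If $\G$ contained the Baumslag--Solitar group $BS(m,n)$, comparing translation lengths would give $|m|=|n|$. Such a group contains $\Z^2$.

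The horizontal midlines of the squares cut $Y$ into a finite graph of finite graphs. The vertex graphs are made of the horizontal edges, and the edge graphs of the midlines. The attaching maps are immersions by Lemma \ref{det}. So $\G$ is the fundamental group of a finite graph of finitely generated free groups.

Suppose finally that $g\neq1$ fixes a ray of the Bass--Serre tree. Then $g$ has an axis in each of the trees of $\widetilde Y$ that correspond to the vertices and edges of this ray. These axes span a half-plane of squares, which $g$ translates horizontally. Modulo $g$, there are finitely many possibilities for the tiles of a row and its orientation. So two rows coincide in $Y$, and repeating the rows between them gives a flat with a period. This contradicts Corollary \ref{aper}.
\end{proof}

\end{document}
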